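\documentclass[12pt,reqno]{amsart}

\usepackage[english]{babel}
\usepackage{amssymb}
\usepackage{a4wide}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\im}{\mathbf{i}}
\newcommand{\normal}{\boldsymbol{n}}
\newcommand{\bphi}{\boldsymbol{\phi}}
\newcommand{\bpsi}{\boldsymbol{\psi}}
\newcommand{\bh}{\boldsymbol{h}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[The Helmholtz equation on trapping polygons]{Stability of the Helmholtz equation and of its least squares discretization on trapping polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The wave number explicit analysis of least squares and Galerkin methods for the Helmholtz equation rests on a bound for the solution operator. For polygons that trap rays, bounds valid at every wave number $k$ have been known only in special configurations. We prove two bounds that need no hypothesis on the trapping. On every polygon whose sides meet at rational multiples of $\pi$, the solution operator is $O(\exp(k^{2/3+\varepsilon}))$, so the exponential growth caused by smooth cavities cannot occur. On every polygon with horizontal and vertical sides, it is polynomially bounded in $k$ once one axis is stretched by any factor outside a set of Hausdorff dimension zero. Both results hold for sound-soft and sound-hard walls with an arbitrarily small absorbing part, and for exterior scattering. In the second case, the $hp$ first order system least squares method solves the plane wave problem accurately at every large wave number, with degree $O(\log k)$ and $O(k^{2})$ unknowns.
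\end{abstract}

\maketitle

\section{Introduction}

First order system least squares (FOSLS) methods are attractive for wave problems because their matrices are Hermitian positive definite on any mesh \cite{Lee00,ChenQiu,BM19}. Their accuracy, like that of the Galerkin method, depends on the stability of the continuous problem. In this paper we study that stability for
\begin{subequations}
\label{pde}
\begin{align}
-\Delta u-k^{2}u&=f\quad\text{in }\Omega,\\
u=0\ \text{ on }\Gamma_{D},\qquad \frac{\partial u}{\partial\normal}=0\ \text{ on }\Gamma_{N},\qquad \frac{\partial u}{\partial\normal}-\im ku&=g\quad\text{on }\Gamma_{R},
\end{align}
\end{subequations}
where $\Omega\subset\R^{2}$ is a polygon, $k\geq1$ is the wave number, and the absorbing part $\Gamma_{R}$ of the boundary is nonempty. For $\Gamma_{R}=\partial\Omega$, Chen and Qiu \cite{ChenQiu} proved a quasi optimal error estimate for the $hp$-FOSLS method when $kh/p$ is small and $p$ grows like $\log k$. They made two assumptions:
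\begin{enumerate}
\item[(A1)] the solution obeys the a priori estimate known for star-shaped domains;
\item[(A2)] the boundary is analytic.
\end{enumerate}
Their analysis follows Melenk and Sauter \cite{MS11}, who ask, in place of (A1), that the solution operator grow at most polynomially in $k$. This hypothesis underlies much of the later theory \cite{EM12,BCM,AGS,GMS}.

Whether it holds depends on the rays trapped by the reflecting walls. For smooth obstacles the solution operator grows at most exponentially \cite{Burq}, and an elliptic cavity attains this rate \cite{BCGLL}. For rough obstacles the growth can be arbitrarily fast, see \cite{CS26}. Polynomial bounds hold in great generality if a set of wave numbers of small measure is discarded \cite{LSW,CS26}, but these results do not say which wave numbers must be avoided.

Polygons are the planar domains that affine meshes represent exactly, and little is known about them at \emph{every} wave number. There are bounds for star-shaped obstacles \cite{CM08}, for nontrapping polygons \cite{BW13}, for a rectangular cavity with one side completely open \cite{BYZ}, and for obstacles that trap rays between parallel walls in a single direction \cite{CSGS}; see the account in \cite{CS26}. A rectangular chamber with a narrow opening already traps rays in infinitely many directions, and none of these results applies to it. To our knowledge it was not known whether such polygons can produce exponential growth.

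We prove that they cannot. For every rational polygon the solution operator is bounded by $\exp(k^{2/3+\varepsilon})$. Our second result is the polynomial bound that the $hp$ theory asks for. It holds for every Lipschitz domain composed of finitely many rectangular pixels, whatever its shape, provided that the aspect ratio of the pixels avoids a set of Hausdorff dimension zero. For these domains we obtain an FOSLS error estimate without (A1) and (A2), and without exceptional wave numbers.

Both bounds come from an observability estimate on translation surfaces. The closest earlier results of this kind concern the torus \cite{BZ12}, observation from a neighborhood of all the vertices \cite{HHM}, or a density one subsequence of eigenfunctions \cite{MR12}. The proof starts from a wave that is extremely small on some open set. A duality argument with Gaussian beams, followed by the two-constants theorem, shows that no corner diffracts this wave. Its derivatives are therefore again approximate eigenfunctions, and they are linearly independent in a quantitative sense. We contradict this in two ways. For the first bound, short closed paths force a linear relation between the derivatives. For the second, independence forces two eigenvalues to cross as the polygon is stretched, and crossings are rare.

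Several ingredients are classical. The description of diffraction by a cone goes back to Sommerfeld, see \cite{CT82}, and the rigidity of corners is used in a different way in \cite{BPS}. We use the density of rays on translation surfaces \cite{MT02} and a form of the thick--thin decomposition of Masur and Smillie \cite{MaSm}. The exponent $2/3$ is the counterpart of Jarn\'ik's bound for lattice points on short arcs \cite{Jarnik}. Our results do not cover irrational polygons or three dimensions, and the exponent in the polynomial bound is not explicit.

The paper is organized as follows. Section 2 states the method and the main results. Section 3 derives the stability estimates from the observability estimate. Section 4 collects auxiliary results, Section 5 contains the duality argument, and Section 6 proves the observability estimate. Section 7 treats the convergence of the FOSLS method.

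\section{The first order system least squares method, and main results}

\subsection{Geometry of the domain}
A polygon is a bounded, connected, Lipschitz domain whose boundary consists of finitely many segments, called sides. Holes are allowed. Each side carries one boundary condition, and a point where the condition changes counts as a vertex.

\begin{definition}
A polygon is \emph{rational} if the angle between the directions of any two sides is a rational multiple of $\pi$. It is \emph{rectilinear} if all its sides are parallel to the axes. For $t>0$ we put $\Omega_{t}=\{(x_{1},tx_{2}):x\in\Omega\}$.
\end{definition}

Let $W=\{v\in H^{1}(\Omega):v=0\text{ on }\Gamma_{D}\}$. We write $\Vert\cdot\Vert$ and $(\cdot,\cdot)$ for the $L^{2}$ norm and inner product on the whole domain, and set
\begin{align*}
B_{k}(u,v)=(\nabla u,\nabla v)-k^{2}(u,v)-\im k\langle u,v\rangle_{\Gamma_{R}},\qquad \Vert v\Vert_{k}^{2}=\Vert\nabla v\Vert^{2}+k^{2}\Vert v\Vert^{2}.
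\end{align*}
The norm $\rho(k)$ of the solution operator is the smallest constant such that
\begin{align}
\label{rho}
\Vert u\Vert_{k}\leq\rho(k)\sup_{0\neq v\in W}\frac{|B_{k}(u,v)|}{\Vert v\Vert_{k}}\qquad\forall u\in W.
\end{align}
It is finite by unique continuation and the Fredholm alternative. Assumption (A1) corresponds to $\rho(k)=O(k)$.

\subsection{First order system least squares method}
Let $\boldsymbol{V}$ consist of the fields $\bpsi\in H(\mathrm{div},\Omega)$ with $\bpsi\cdot\normal\in L^{2}(\partial\Omega)$ and $\bpsi\cdot\normal=0$ on $\Gamma_{N}$. As in \cite{ChenQiu}, the pair $(\bphi,u)$ with $\bphi=\im k^{-1}\nabla u$ is the zero of
\begin{align*}
R(\bpsi,v)=\Vert\im k\bpsi+\nabla v\Vert^{2}+\Vert\im kv+\nabla\cdot\bpsi+\im k^{-1}f\Vert^{2}+k\Vert\bpsi\cdot\normal+v-\im k^{-1}g\Vert_{L^{2}(\Gamma_{R})}^{2}.
\end{align*}
The FOSLS solution $(\bphi_{h},u_{h})$ minimizes $R$ over a finite dimensional subspace $\boldsymbol{V}_{h}\times W_{h}$ of $\boldsymbol{V}\times W$.

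On a rectilinear polygon we use the following spaces. Given a degree $p$ and a small constant $c_{*}$, partition each axis so that the coordinates of the vertices are nodes and every interval $I$ satisfies
\begin{align}
\label{mesh}
\tfrac{1}{4}c_{*}\ell_{I}\leq|I|\leq c_{*}\ell_{I},\qquad \ell_{I}=\min\big(p/k,\ e^{-p}+\dist(I,\text{vertex coordinates})\big).
\end{align}
On the product mesh, $W_{h}$ consists of continuous functions of degree $p$ in each variable, and $\boldsymbol{V}_{h}$ is the Raviart--Thomas space with local space $Q_{p,p-1}\times Q_{p-1,p}$. Each axis has $O(k/p+p)$ intervals, so there are $O((k+p^{2})^{2})$ unknowns.

\subsection{Main results}

\begin{theorem}[Subexponential stability]
\label{thm_rational}
Let $\Omega$ be a rational polygon and $\varepsilon>0$. Then $\rho(k)\leq\exp(k^{2/3+\varepsilon})$ for all sufficiently large $k$.
\end{theorem}

\begin{theorem}[Polynomial stability]
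\label{thm_rect}
Let $\Omega$ be a rectilinear polygon. There is a set $\mathcal{T}\subset(0,\infty)$ of Hausdorff dimension zero with the following property. For every $t\notin\mathcal{T}$ there is $N$ such that, on $\Omega_{t}$, $\rho(k)\leq k^{N}$ for all sufficiently large $k$.
\end{theorem}

\begin{theorem}[Exterior problems]
\label{thm_ext}
Let $\mathcal{O}$ be a finite union of disjoint closed polygons with connected complement, each side being sound-soft or sound-hard. Let $\mathcal{R}(k)$ be the outgoing resolvent of $-\Delta-k^{2}$ outside $\mathcal{O}$, and let $\chi\in C_{c}^{\infty}(\R^{2})$. If the sides of $\mathcal{O}$ make rational angles with each other, the bound of Theorem~\ref{thm_rational} holds for $\Vert\chi\mathcal{R}(k)\chi\Vert_{L^{2}\to L^{2}}$. If $\mathcal{O}$ is rectilinear, the conclusion of Theorem~\ref{thm_rect} holds for this norm and the obstacles $\mathcal{O}_{t}$.
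\end{theorem}

\begin{theorem}[Convergence]
\label{thm_fosls}
For any polygon and any conforming spaces,
\begin{align}
\label{cea}
\Vert u-u_{h}\Vert_{k}+k\Vert\bphi-\bphi_{h}\Vert\leq C\rho(k)\min_{\boldsymbol{V}_{h}\times W_{h}}R^{1/2},
\end{align}
with $C$ depending only on the polygon. Now let the domain be $\Omega_{t}$ with $t\notin\mathcal{T}$, as in Theorem~\ref{thm_rect}. Let $f=0$ and $g=(\partial_{\normal}-\im k)e^{\im k\theta\cdot x}$ with $|\theta|=1$. There are $c_{*},b,C>0$, independent of $k$, $p$ and $\theta$, such that on the mesh \eqref{mesh}
\begin{align}
\label{conv}
\Vert u-u_{h}\Vert_{k}+k\Vert\bphi-\bphi_{h}\Vert\leq k^{C}e^{-bp}
\end{align}
for all sufficiently large $k$ and $\log k\leq p\leq k$. Thus any prescribed algebraic accuracy in $1/k$ is reached with $p=O(\log k)$ and $O(k^{2})$ unknowns.
\end{theorem}

\section{Stability}

A translation surface $X$ is a compact connected flat surface whose charts, outside a finite set $\Sigma$, differ by translations. Each point of $\Sigma$ is a cone point of angle $2\pi q$ with $q\in\mathbb{N}$. We allow $q=1$, and can therefore assume $\Sigma\neq\emptyset$. The derivatives $\partial_{1},\partial_{2}$ are globally defined on $X\setminus\Sigma$, and $\Delta$ is the Laplacian with form domain $H^{1}(X)$. Stretching the second coordinate by $t$ gives a translation surface $X_{t}$.

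Since $X$ is bi-Lipschitz equivalent to a smooth surface, the usual Sobolev and Poincar\'e inequalities hold. For the same reason, the eigenvalues $0=\lambda_{1}<\lambda_{2}\leq\dots$ of $-\Delta$ satisfy $\lambda_{n}\asymp n$ for $n\geq2$.

For a nonempty open set $\omega\subset X$ we consider the estimate
\begin{align}
\label{obs}
\Vert v\Vert_{H^{1}(X)}\leq\Lambda(k)\big(\Vert(\Delta+k^{2})v\Vert_{H^{-1}(X)}+\Vert v\Vert_{L^{2}(\omega)}\big)\qquad\forall v\in H^{1}(X).
\end{align}

\begin{theorem}[Observability]
\label{thm_obs}
Let $X$ be a translation surface.
\begin{enumerate}
\item[(i)] For all $\omega$ and $\varepsilon>0$, \eqref{obs} holds for large $k$ with $\Lambda(k)=\exp(k^{2/3+\varepsilon})$.
\item[(ii)] For all $t$ outside a set of Hausdorff dimension zero, and all $\omega\subset X_{t}$, \eqref{obs} holds on $X_{t}$ for large $k$ with $\Lambda(k)=k^{N}$, where $N=N(t,\omega)$.
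\end{enumerate}
\end{theorem}

We prove this in Section 6. Here we deduce the stability theorems from it.

\begin{lemma}
\label{lemma_unfold}
Let $\Omega'$ be a rational polygon with only Dirichlet and Neumann sides. Let $W'$ be the space of $H^{1}(\Omega')$ functions that vanish on the Dirichlet sides. Then part (i) of Theorem~\ref{thm_obs} holds with $W'$ and its dual in place of $H^{1}(X)$ and $H^{-1}(X)$. If $\Omega'$ is rectilinear, so does part (ii), for the polygons $\Omega'_{t}$.
\end{lemma}

\begin{proof}
To a side $S$ we attach $s_{S}=(\sigma_{S},\pm1)\in O(2)\times\{\pm1\}$. Here $\sigma_{S}$ is the linear reflection in the direction of $S$, and the sign is negative for Dirichlet sides. These elements generate a finite group $G$. Take one copy of $\overline{\Omega'}$ for each $\mathfrak{g}\in G$, placed in the plane by the first component of $\mathfrak{g}$, and glue the copies $\mathfrak{g}$ and $\mathfrak{g}s_{S}$ along $S$. The result is a translation surface $X$. For rectilinear $\Omega'$, the surface associated with $\Omega'_{t}$ is $X_{t}$.

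Extend $v\in W'$ to the copy $\mathfrak{g}$ as $\operatorname{sgn}(\mathfrak{g})v$, where $\operatorname{sgn}$ is the second component. The extension is in $H^{1}(X)$. Conversely, the signed sum of the restrictions of a test function in $H^{1}(X)$ to the copies belongs to $W'$. So the residual of the extension is bounded by a constant times that of $v$, and Theorem~\ref{thm_obs} applies.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm_rational} and \ref{thm_rect}]
Let $\sigma$ be a compact segment in the interior of a Robin side. Attach a small rectangle $Q$ to $\Omega$ along $\sigma$, on the outside. The enlarged polygon $\Omega'$ is rational, and it is rectilinear if $\Omega$ is. We give it the Dirichlet condition on $\Gamma_{D}$ and the Neumann condition elsewhere. It suffices to show that \eqref{obs} on $\Omega'$, with $\omega=Q$, implies $\rho(k)\leq Ck^{C}\Lambda(k)^{4}$.

Given $u\in W$, solve the coercive problem $B_{k}(u_{0},v)+2k^{2}(u_{0},v)=B_{k}(u,v)$ for all $v\in W$. Then $\Vert u_{0}\Vert_{k}$ is at most the supremum in \eqref{rho}, and $u-u_{0}$ solves \eqref{pde} with $f=2k^{2}u_{0}$ and $g=0$. So we only need to treat $f\in L^{2}(\Omega)$ and $g=0$.

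Let $\Vert u\Vert_{k}=1$ and $\Vert f\Vert=\epsilon\leq1$. The imaginary part of $B_{k}(u,u)=(f,u)$ gives $\Vert u\Vert_{L^{2}(\Gamma_{R})}\leq\epsilon^{1/2}/k$. Local $H^{2}$ regularity near $\sigma$ gives $\Vert u\Vert_{H^{1}(\sigma)}\leq Ck$. Hence $\Vert u\Vert_{H^{1/2}(\sigma)}\leq C\epsilon^{1/4}$, and $u$ has an extension $\tilde u\in W'$ with $\Vert\tilde u\Vert_{H^{1}(Q)}\leq C\epsilon^{1/4}$. For $v\in W'$,
\begin{align*}
(\nabla\tilde u,\nabla v)_{\Omega'}-k^{2}(\tilde u,v)_{\Omega'}=(f,v)_{\Omega}+\im k\langle u,v\rangle_{\Gamma_{R}}+(\nabla\tilde u,\nabla v)_{Q}-k^{2}(\tilde u,v)_{Q}.
\end{align*}
The right hand side is at most $Ck^{2}\epsilon^{1/4}\Vert v\Vert_{H^{1}(\Omega')}$ in modulus. So \eqref{obs} gives $1\leq Ck^{3}\Lambda(k)\epsilon^{1/4}$, which is the required lower bound on $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_ext}]
Let the obstacle and the support of $\chi$ lie in $|x|<R_{0}$. Let $u=\mathcal{R}(k)f$ with $f$ supported in that disc. Normalize $u$ to have unit $L^{2}$ norm on $|x|<2R_{0}$, and suppose $\Vert f\Vert=\epsilon\leq1$.

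For $r\geq R_{0}$ we have $u=\sum_{n}c_{n}H_{n}^{(1)}(kr)e^{\im n\vartheta}$, and Green's identity gives $4\sum_{n}|c_{n}|^{2}\leq\epsilon$. Let $5R_{0}\leq r\leq8R_{0}$ and $R_{0}\leq r'\leq2R_{0}$. The function $|H_{n}^{(1)}|$ is decreasing, and Debye's asymptotics \cite[\S10.19]{DLMF} give
\begin{align*}
|H_{n}^{(1)}(kr)|\leq C\quad\text{if }|n|\leq4kR_{0},\qquad |H_{n}^{(1)}(kr)|\leq Ce^{-c|n|}|H_{n}^{(1)}(kr')|\quad\text{if }|n|>4kR_{0}.
\end{align*}
(This step is from \cite{Burq}.) By Caccioppoli's inequality, the $H^{1}$ norm of $u$ on $6R_{0}<|x|<7R_{0}$ is at most $Ck(\epsilon^{1/2}+e^{-ck})$.

Let $\zeta$ be a cutoff equal to one for $|x|\leq6R_{0}$ and to zero for $|x|\geq7R_{0}$. Let $\Omega'$ be the part of a large square outside $\mathcal{O}$, one side of the square being parallel to a side of $\mathcal{O}$. Apply Lemma~\ref{lemma_unfold} to $\zeta u$, with $\omega$ a disc on which $\zeta=0$. This gives $1\leq Ck\Lambda(k)(\epsilon^{1/2}+e^{-ck})$. Since $\Lambda(k)=e^{o(k)}$, we get $\epsilon\geq c(k\Lambda(k))^{-2}$. In the rectilinear case we use the stretched domains $\Omega'_{t}$, and take the union of the exceptional sets over a sequence of increasing squares.
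\end{proof}

\begin{remark}
Lemma~\ref{lemma_unfold} also applies to eigenfunctions. Every normalized Dirichlet or Neumann eigenfunction of a rational polygon, with large eigenvalue $k^{2}$, has norm at least $\exp(-k^{2/3+\varepsilon})$ on any fixed open set. For a rectilinear polygon with a nonexceptional stretching, this norm is at least $k^{-N}$.
\end{remark}

We close the section by reformulating \eqref{obs}. Let $E(k,L)$ be the span of the eigenfunctions of $X$ whose eigenvalue $\kappa^{2}$, $\kappa\geq0$, satisfies $|\kappa-k|\leq e^{-L}$.

\begin{definition}
\label{def_critical}
The pair $(k,L)$ is \emph{critical} if there is $v\in E(k,L)$ with $\Vert v\Vert=1$ and $\Vert v\Vert_{L^{2}(\omega)}\leq e^{-L}$.
\end{definition}

\begin{lemma}
\label{lemma_critical}
If $L\geq1$ and $(k,L)$ is not critical, then \eqref{obs} holds with $\Lambda(k)=Ck^{2}e^{2L}$.
\end{lemma}

\begin{proof}
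Write $v=v'+v''$ with $v'\in E(k,L)$ and $v''\perp E(k,L)$. The spectral theorem gives $\Vert v''\Vert_{H^{1}}\leq Cke^{L}\Vert(\Delta+k^{2})v\Vert_{H^{-1}}$. Moreover,
\begin{align*}
\Vert v'\Vert_{H^{1}}\leq Ck\Vert v'\Vert\leq Cke^{L}\Vert v'\Vert_{L^{2}(\omega)}\leq Cke^{L}\big(\Vert v\Vert_{L^{2}(\omega)}+\Vert v''\Vert\big).
\end{align*}
Adding the two bounds completes the proof.
\end{proof}

\section{Auxiliary results}

We fix $X$ and $\omega$. After shrinking $\omega$, we may assume that it is a disc whose closure avoids $\Sigma$. Let $\omega'\Subset\omega$ be a smaller disc. The \emph{displacement} of a path is the vector $\int(dx_{1},dx_{2})$. Choose $r_{0}>0$ so small that the discs of radius $4r_{0}$ about the points of $\Sigma$ are standard cones, disjoint from each other and from $\omega$, and that every closed path of length less than $r_{0}$ has zero displacement.

We work along a sequence of pairs $(k,L)$ with
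\begin{align}
\label{seq}
k\to\infty,\qquad L/\log k\to\infty,\qquad L\leq k^{3/4}.
\end{align}
A quantity is \emph{negligible}, written $\negl$, if it is $O(e^{-cL})$ for some $c>0$ independent of $k$. Factors $e^{o(L)}$, such as $k^{C}$ and $e^{CL^{2}/k}$, preserve negligibility. We put $D=(D_{1},D_{2})=-\im k^{-1}\nabla$.

\subsection{Interior estimates}

\begin{lemma}
\label{lemma_interior}
Let $U\subset X\setminus\Sigma$ be open and $U'\Subset U$. For $v\in E(k,L)$ and $|\alpha|\leq k$,
\begin{align*}
\sup_{U'}|D^{\alpha}v|\leq C^{|\alpha|+1}k\big(\Vert v\Vert_{L^{2}(U)}+e^{-L}\Vert v\Vert\big).
\end{align*}
\end{lemma}

\begin{proof}
Write $v=\sum_{j}v_{j}$, where the $v_{j}$ are eigenfunctions with distinct eigenvalues $\kappa_{j}^{2}$. The function $V(x,s)=\sum_{j}v_{j}(x)e^{\kappa_{j}s}$ is harmonic on $U\times\R$. By orthogonality,
\begin{align*}
\Vert V(\cdot,s)\Vert_{L^{2}(U)}\leq e^{k|s|}\big(\Vert v\Vert_{L^{2}(U)}+Ce^{-L}\Vert v\Vert\big)\qquad\text{for }|s|\leq1.
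\end{align*}
Apply Cauchy's estimates for harmonic functions on balls of radius $c(|\alpha|+1)/k$.
\end{proof}

\subsection{Gaussian beams on a cone}
Let $\mathcal{H}_{\nu}(x)=e^{\im\pi\nu/2}H_{\nu}^{(1)}(x)$.

\begin{lemma}
\label{lemma_beam}
For $x\geq1$, $\mathcal{H}_{\nu}(x)$ is an even entire function of $\nu$, and
\begin{align}
\label{hankel}
|\partial_{x}^{j}\mathcal{H}_{\nu}(x)|\leq Ce^{2|\nu|^{2}/x},\qquad j=0,1,2.
\end{align}
Let $q\in\mathbb{N}$, $\vartheta_{0}\in\R$ and $|\kappa-k|\leq1$. For large $k$, the function
\begin{align}
\label{beam}
U_{\kappa}(r,\vartheta)=\sum_{\nu\in\Z/q}e^{-\nu^{2}/L}\,\mathcal{H}_{\nu}(\kappa r)\,e^{-\im\nu(\vartheta-\vartheta_{0})}
\end{align}
solves $(\Delta+\kappa^{2})U_{\kappa}=0$ for $r\geq r_{0}$. For bounded $r\geq r_{0}$, the functions $U_{\kappa}$, $\nabla U_{\kappa}$ and their first derivatives in $\kappa$ are $O(k^{C})$. For fixed $\delta>0$, both $U_{\kappa}$ and $\nabla U_{\kappa}$ are negligible where $\dist(\vartheta,\vartheta_{0}+2\pi q\Z)\geq\delta$.
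\end{lemma}

\begin{proof}
By \cite[(10.9.18)]{DLMF},
\begin{align*}
\mathcal{H}_{\nu}(x)=\frac{1}{\pi\im}\int e^{\im x\cosh s-\nu s}\,ds,\qquad s=\tau+\im\arctan(\sinh\tau),\quad\tau\in\R.
\end{align*}
The contour is symmetric, so $\mathcal{H}_{\nu}$ is even in $\nu$. On the contour we have $|s|\leq\sqrt2|\tau|$, $|\cosh s|\leq e^{|\tau|}$ and $\operatorname{Im}\cosh s=\sinh\tau\tanh\tau\geq\tau^{2}/2$. So the left side of \eqref{hankel} is at most $C\int\exp(-x\tau^{2}/2+(\sqrt2|\nu|+2)|\tau|)\,d\tau$, which gives \eqref{hankel}.

For large $k$ we have $2/(\kappa r)\leq1/(2L)$. Hence \eqref{beam} converges and obeys the polynomial bounds. By Poisson summation it equals $q$ times the sum of the integrals
\begin{align*}
\int_{\R}e^{-\nu^{2}/L}\mathcal{H}_{\nu}(\kappa r)e^{-\im\nu\vartheta'}\,d\nu,\qquad\vartheta'\in\vartheta-\vartheta_{0}+2\pi q\Z.
\end{align*}
On the line $\nu=\mu-\im L\vartheta'/3$, the integrand is at most $C\exp(-\mu^{2}/(2L)-L\vartheta'^{2}/6)$. Moving the contour there proves the last claim for $U_{\kappa}$. The same argument applies to its gradient.
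\end{proof}

\subsection{Short closed paths}
Rotate the coordinates on $X$ by any angle. For $T>0$ consider the flat metric $T^{-2}dx_{1}^{2}+T^{2}dx_{2}^{2}$. We call it the $T$-metric. It has the same area $|X|$ as the original one.

\begin{lemma}
\label{lemma_loops}
There are $J$ and $C_{1}$, depending only on $X$, with the following property. For every rotation and every $T$ there is a set $\mathcal{P}$ of at most $J$ vectors, each of Euclidean length at least $r_{0}/2$, such that every point of $X$ lies on a closed piecewise straight path of $T$-length at most $C_{1}$ whose displacement belongs to $\mathcal{P}$.
\end{lemma}

\begin{proof}
Put $a=|X|^{1/2}$. Unless stated otherwise, lengths and velocities refer to the $T$-metric.

First let $c\in\Sigma$. Let $\sigma(s)$, $0\leq s\leq2a$, be a path from $c$ with unit speed in the second coordinate direction, continued through points of $\Sigma$ in any way. Let $\Phi(s,\tau)$, $0\leq\tau\leq2a$, be the point reached from $\sigma(s)$ after time $\tau$ in the first coordinate direction. Outside finitely many values of $s$, $\Phi$ is defined and is a local isometry. Its domain has area $4|X|$, so it is not injective.

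Flowing backwards, we find $\sigma(s)=\Phi(s',\tau)$ with $(\tau,s'-s)\neq0$. This gives a closed path with two perpendicular legs and a nonzero displacement $\bh$. Its length in the original metric is at most $\sqrt2|\bh|$, so $|\bh|\geq r_{0}/2$. We put $\bh$ in $\mathcal{P}$. Any point within distance $10a$ of $c$ can be joined to this path by a path of bounded length, traversed twice.

Next let $\dist(x,\Sigma)>10a$. The exponential map at $x$ is a local isometry on the disc of radius $10a$, and it is not injective on the disc of radius $a$. If it takes the same value at $y$ and $y'$, it is invariant under translation by $y-y'$ wherever this makes sense. So $x$ lies on a closed geodesic of length at most $2a$. We take this geodesic to be primitive, hence simple, and put its displacement in $\mathcal{P}$. Its original length is at least $r_{0}$.

It remains to count these displacements. Suppose two such geodesics meet and are not parallel. At the common point, the exponential map is a local isometry on the disc of radius $9a$ and has two independent periods of length at most $2a$. The image of the closed period parallelogram is then open and closed in $X$ and avoids $\Sigma$, which is impossible. Parallel geodesics that meet coincide. Thus geodesics whose displacements differ, even up to sign, are disjoint. They are also essential and pairwise nonisotopic, because the displacement depends only on the homology class. The number of such curves is bounded in terms of the genus.
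\end{proof}

\section{Duality argument}

In this section the pairs \eqref{seq} are critical, and $v$ is as in Definition~\ref{def_critical}. We write $v=\sum_{j}v_{j}$, where the $v_{j}$ are eigenfunctions with distinct eigenvalues $\kappa_{j}^{2}$. There are $O(k^{2})$ terms, each of norm at most one.

\subsection{Absence of diffraction}
Let $c\in\Sigma$ have angle $2\pi q$. In polar coordinates about $c$,
\begin{align}
\label{bessel}
v_{j}=\sum_{\nu\in\Z/q}a_{\nu,j}J_{|\nu|}(\kappa_{j}r)e^{\im\nu\vartheta},\qquad\text{and we put}\quad a_{\nu}=\sum_{j}a_{\nu,j}.
\end{align}
The terms with $\nu\in\Z$ are smooth functions of the planar coordinates. The others are singular at $c$.

\begin{lemma}
\label{lemma_corner}
There is $c_{0}>0$ such that $a_{\nu}$ is negligible, uniformly for $\nu\notin\Z$ with $|\nu|\leq c_{0}L$.
\end{lemma}

\begin{proof}
For real $\nu$ we have the Wronskian relation
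\begin{align}
\label{wronskian}
r\big(J_{|\nu|}(\kappa r)\,\partial_{r}\mathcal{H}_{\nu}(\kappa r)-\mathcal{H}_{\nu}(\kappa r)\,\partial_{r}J_{|\nu|}(\kappa r)\big)=\frac{2\im}{\pi}e^{\im\pi|\nu|/2}.
\end{align}
Use it at $r=r_{0}$, together with Lemma~\ref{lemma_interior} and \eqref{hankel}. This gives
\begin{align}
\label{coef}
|a_{\nu,j}|\leq k^{C}e^{C\nu^{2}/k}.
\end{align}
Hence the two series
\begin{align*}
A^{\pm}(\vartheta)=\sum_{\nu}a_{\nu}e^{-\nu^{2}/L}e^{\pm\im\pi|\nu|/2}e^{\im\nu\vartheta}
\end{align*}
converge absolutely, and the sum of the moduli of their terms is $O(k^{C})$.

There are only countably many segments that join two points of $\Sigma$. In a direction not parallel to any of them, every infinite ray is dense in $X$ \cite[Theorem~1.8]{MT02}. So there is an angle $\vartheta_{*}$ such that the three rays leaving $c$ at the angles $\vartheta_{*}$ and $\vartheta_{*}\pm\pi$ are dense and do not meet $\Sigma$ again.

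Let $\vartheta_{1}$ be one of these angles. There are $R_{1}>r_{0}$ and $\delta>0$, independent of $k$, such that the sector
\begin{align*}
r_{0}\leq r\leq R_{1},\qquad|\vartheta-\vartheta_{1}|\leq2\delta
\end{align*}
is mapped into $X\setminus\Sigma$ by a local isometry, with its outer arc mapped into $\omega'$. We take the same $\delta$ for the three angles.

Let $|\vartheta_{0}-\vartheta_{1}|\leq\delta$. Apply Green's identity on the sector to $v_{j}$ and to the beam $U_{\kappa_{j}}$ of \eqref{beam}. By Lemmas~\ref{lemma_interior} and \ref{lemma_beam}, the two straight sides contribute negligible terms, and the inner arc can be completed to the full circle with a negligible error. Sum over $j$ and use \eqref{wronskian}. On the outer arc we may replace $U_{\kappa_{j}}$ by $U_{k}$, since $|\kappa_{j}-k|\leq e^{-L}$. We obtain
\begin{align*}
4\im q\,A^{+}(\vartheta_{0})=\int_{\text{outer arc}}\big(v\,\partial_{r}U_{k}-U_{k}\,\partial_{r}v\big)\,ds+\negl.
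\end{align*}
The integral is negligible by Lemma~\ref{lemma_interior}, because $\Vert v\Vert_{L^{2}(\omega)}\leq e^{-L}$. The conjugate beams give the same conclusion for $A^{-}(\vartheta_{0})$.

In the following combination, all terms with $\nu\leq0$ cancel:
\begin{align*}
F(z)=A^{+}(z+\pi)-A^{-}(z)=\sum_{\nu>0}a_{\nu}e^{-\nu^{2}/L}e^{-\im\pi\nu/2}\big(e^{2\pi\im\nu}-1\big)e^{\im\nu z}.
\end{align*}
Thus $F$ is holomorphic and $O(k^{C})$ in the upper half plane. It has period $2\pi q$, and it is negligible on $[\vartheta_{*}-\delta,\vartheta_{*}+\delta]$. The periodic copies of this interval have harmonic measure bounded below on the line $\operatorname{Im}z=1$. By the two-constants theorem, $F$ is negligible on that line.

Taking Fourier coefficients on the line, we find
\begin{align*}
|a_{\nu}|\,|e^{2\pi\im\nu}-1|\leq Ce^{\nu+\nu^{2}/L}e^{-cL}\qquad\text{for }\nu>0.
\end{align*}
For $\nu\in(\Z/q)\setminus\Z$, the factor $|e^{2\pi\im\nu}-1|$ is bounded below. This proves the claim for $\nu>0$. For $\nu<0$, use $A^{+}(z-\pi)-A^{-}(z)$ in the lower half plane.
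\end{proof}

\subsection{Differentiating the approximate eigenfunction}
We write $|D|^{2}=D_{1}^{2}+D_{2}^{2}=-k^{-2}\Delta$.

\begin{lemma}
\label{lemma_smooth}
There are $c_{1}>0$ and a function $w$ such that, with $m=\lfloor c_{1}L\rfloor$, the derivatives of $w$ of order at most $m+2$ extend continuously to $X$, $\Vert w-v\Vert=\negl$, and
\begin{align}
\label{smooth}
2^{m}\max_{|\alpha|\leq m}\Big(\Vert D^{\alpha}(1-|D|^{2})w\Vert+\Vert D^{\alpha}w\Vert_{L^{2}(\omega')}\Big)=\negl.
\end{align}
\end{lemma}

\begin{proof}
Let $c_{1}\leq c_{0}/2$. The constants $c$ and $C$ below do not depend on $c_{1}$. To simplify the notation, we suppress the sum over the points of $\Sigma$.

Let $\chi$ be the lift to the cone of a planar cutoff that equals one for $r\leq r_{0}$, vanishes for $r\geq2r_{0}$, and satisfies $|\partial^{\alpha}\chi|\leq(Cm)^{|\alpha|}$ for $|\alpha|\leq m+2$. Such a cutoff is obtained by repeated convolution. Since $m\leq k$, we have $|D^{\alpha}\chi|\leq C^{|\alpha|}$. Define
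\begin{align*}
s_{j}=\sum_{\nu\notin\Z,\ |\nu|\leq m+2}a_{\nu,j}J_{|\nu|}(\kappa_{j}r)e^{\im\nu\vartheta},\qquad w_{j}=v_{j}-\chi s_{j},\qquad w=\sum_{j}w_{j}.
\end{align*}
The singular terms left in $w_{j}$ vanish at the cone point to order greater than $m+2$. So $w_{j}$ has the stated regularity, and integration by parts produces no terms at $\Sigma$.

For $\mu\geq0$ we have $|J_{\mu}(x)|\leq1$ and $|xJ_{\mu}'(x)|\leq\mu+x$. With \eqref{coef}, this shows that $\sum_{j}s_{j}$ differs by $e^{-L+o(L)}$ from the corresponding sum with coefficients $a_{\nu}$ and wave number $k$. By Lemma~\ref{lemma_corner}, $\Vert w-v\Vert$ is negligible.

On the annulus $r_{0}\leq r\leq2r_{0}$ we use
\begin{align*}
(\partial_{1}\pm\im\partial_{2})\big(J_{\mu}(\kappa r)e^{\im\mu\vartheta}\big)=\mp\kappa J_{\mu\pm1}(\kappa r)e^{\im(\mu\pm1)\vartheta},
\end{align*}
and we bound $J_{\mu}=\operatorname{Re}H_{\mu}^{(1)}$, for real $\mu$ of either sign, by \eqref{hankel}. It follows that, for $|\nu|,|\alpha|\leq m+2$, the function $D^{\alpha}(J_{|\nu|}(\kappa r)e^{\im\nu\vartheta})$ and its derivative in $\kappa$ are at most $C^{m}e^{o(L)}$ there. Therefore, by \eqref{coef} and Lemma~\ref{lemma_corner},
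\begin{align}
\label{comm}
\Vert D^{\alpha}[\Delta,\chi]s_{j}\Vert\leq C^{m}e^{o(L)},\qquad\Big\Vert D^{\alpha}[\Delta,\chi]\sum_{j}s_{j}\Big\Vert\leq C^{m}e^{-cL},\qquad|\alpha|\leq m.
\end{align}

We have $(\Delta+\kappa_{j}^{2})w_{j}=-[\Delta,\chi]s_{j}$. Differentiating and integrating by parts gives
\begin{align*}
\Vert DD^{\alpha}w_{j}\Vert\leq2\Vert D^{\alpha}w_{j}\Vert+\Vert D^{\alpha}[\Delta,\chi]s_{j}\Vert.
\end{align*}
By induction, $\Vert D^{\alpha}w_{j}\Vert\leq C^{m}e^{o(L)}$ for $|\alpha|\leq m$. Now
\begin{align*}
k^{2}(1-|D|^{2})w=\sum_{j}(k^{2}-\kappa_{j}^{2})w_{j}-[\Delta,\chi]\sum_{j}s_{j},
\end{align*}
so \eqref{comm} gives $\Vert D^{\alpha}(1-|D|^{2})w\Vert\leq C^{m}e^{-cL}$. On $\omega$ we have $w=v$, and Lemma~\ref{lemma_interior} gives the same bound for $\Vert D^{\alpha}w\Vert_{L^{2}(\omega')}$. We finish by choosing $c_{1}$ so small that $(2C)^{m}\leq e^{cL/2}$.
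\end{proof}

Let $Z=D_{1}+\im D_{2}$ and $\bar Z=D_{1}-\im D_{2}$. They are formal adjoints of each other, and $Z\bar Z=|D|^{2}$. We call a polynomial $P$ in $Z,\bar Z$ \emph{admissible} if its degree is at most $m/5$ and the sum of the moduli of its coefficients is $O(k^{C})$. We write $P(\xi)$ for its value when $D$ is replaced by $\xi\in\R^{2}$.

\begin{lemma}
\label{lemma_calculus}
Let $P$ be admissible, let $e\in\R^{2}$ be a unit vector, and let $a\in[-2,2]$. Then
\begin{subequations}
\begin{align}
\label{upper}
\Vert Pw\Vert&\leq\max_{|\xi|=1}|P(\xi)|\,\Vert w\Vert+\negl,\\
\label{lower}
\Vert Pw\Vert&\leq Ck^{2}\Vert(e\cdot D-a)Pw\Vert+\negl.
\end{align}
\end{subequations}
\end{lemma}

\begin{proof}
Let $G$ be a polynomial of degree at most $m$ that has polynomially bounded coefficients and vanishes on the unit circle. Cancelling the factors $Z\bar Z$ in each monomial, we write $G=G_{1}(1-Z\bar Z)$, where $G_{1}$ has polynomially bounded coefficients. By \eqref{smooth},
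\begin{align}
\label{circle}
\Vert Gw\Vert=\negl.
\end{align}

Let $M$ be the maximum in \eqref{upper}. By the Fej\'er--Riesz theorem there is a polynomial $P_{1}$ in $Z$, of degree at most $2m/5$, with $|P|^{2}+|P_{1}|^{2}=M^{2}$ on the circle. Its coefficients are bounded by $M$. Apply \eqref{circle} to $M^{2}-P^{*}P-P_{1}^{*}P_{1}$ and take the inner product with $w$. This gives $\Vert Pw\Vert^{2}+\Vert P_{1}w\Vert^{2}=M^{2}\Vert w\Vert^{2}+\negl$, and \eqref{upper} follows.

For \eqref{lower}, let $z=\xi_{1}+\im\xi_{2}$ and let $y$ have continuous derivatives of order two on $X$. Integration by parts gives $\Vert(Z-z)y\Vert=\Vert(D-\xi)y\Vert$. Since $\xi$ is real, $|\nabla|y||\leq k|(D-\xi)y|$. The Poincar\'e inequality for $|y|$ on the connected surface $X$ now gives
\begin{align}
\label{poincare}
\Vert y\Vert\leq C\Vert y\Vert_{L^{2}(\omega')}+Ck\Vert(Z-z)y\Vert.
\end{align}
Identify $e$ with a complex number of modulus one. On the unit circle,
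\begin{align*}
2eZ\,(e\cdot D-a)=Z^{2}-2aeZ+e^{2}=(Z-z_{1})(Z-z_{2}),
\end{align*}
with bounded roots $z_{1},z_{2}$. Apply \eqref{poincare} to $Pw$ and to $(Z-z_{2})Pw$. The norms on $\omega'$ are negligible by \eqref{smooth}. With \eqref{circle}, we get
\begin{align*}
\Vert Pw\Vert\leq Ck^{2}\Vert Zy\Vert+\negl,\qquad y=(e\cdot D-a)Pw.
\end{align*}
Finally, $\Vert Zy\Vert^{2}=(Z\bar Zy,y)=\Vert y\Vert^{2}+\negl$ by \eqref{circle}.
\end{proof}

\section{Proof of the observability estimate}

\subsection{The subexponential bound}

\begin{proof}[Proof of Theorem~\ref{thm_obs}(i)]
Fix $0<\gamma\leq1/24$ and let $L=k^{2/3+2\gamma}$. By Lemma~\ref{lemma_critical}, it suffices to show that $(k,L)$ is not critical for large $k$. Suppose that it is critical along a sequence, and take $w$ and $m$ from Lemma~\ref{lemma_smooth}.

\emph{Step 1: localization in direction.} Let $s=k^{-2/3-\gamma}$. For an angle $\theta_{0}$ define
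\begin{align*}
P=1+\sum_{1\leq n\leq m/8}e^{-n^{2}s^{2}}\big(e^{-\im n\theta_{0}}Z^{n}+e^{\im n\theta_{0}}\bar Z^{n}\big).
\end{align*}
The mean of $P$ over $\theta_{0}$ is $1$. So we can choose $\theta_{0}$ such that $y=Pw$ satisfies $\Vert y\Vert\geq\Vert w\Vert\geq1/2$. Rotate the coordinates so that $\theta_{0}=0$. Since $ms\geq ck^{\gamma}$, Poisson summation gives
\begin{align*}
|P(\cos\theta,\sin\theta)|\leq Ck\big(e^{-\theta^{2}/(4s^{2})}+e^{-ck^{2\gamma}}\big),\qquad|\theta|\leq\pi.
\end{align*}

Put $T=k^{1/3}$ and $\widetilde D=\big(T(\partial_{1}-\im k),\,T^{-1}\partial_{2}\big)$. On the circle, the symbols of the two components are bounded by $k^{4/3}\theta^{2}$ and $k^{2/3}|\theta|$. For $|\theta|=s$ these are $k^{-2\gamma}$ and $k^{-\gamma}$. The embeddings $H^{1}\subset L^{4}$ and $W^{1,4}\subset L^{\infty}$ bound the maximum norm by the $L^{2}$ norms of the derivatives up to order two. Hence \eqref{upper} gives, for each fixed $\alpha$,
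\begin{align}
\label{slow}
\Vert\widetilde D^{\alpha}y\Vert_{L^{\infty}(X)}\leq C_{\alpha}k^{3-\gamma|\alpha|}.
\end{align}

\emph{Step 2: each short closed path gives an equation.} Take $\mathcal{P}$ from Lemma~\ref{lemma_loops}. Let $x(\tau)$ be a closed path as in that lemma, based at $x_{0}$, with displacement $\bh\in\mathcal{P}$. Let $d(\tau)$ be the displacement up to time $\tau$, and put
\begin{align*}
\tilde d=(d_{1}/T,Td_{2}),\qquad\tilde\bh=(h_{1}/T,Th_{2}),\qquad Y=\tilde\bh\cdot\widetilde D=\bh\cdot\nabla-\im kh_{1}.
\end{align*}
Both $\tilde\bh$ and the length of the curve $\tilde d$ are bounded by $C_{1}$.

Fix an integer $\ell\geq2$, and let $\eta=\widetilde D^{\alpha}y$ for a fixed $\alpha$. The function
\begin{align*}
\tau\mapsto e^{-\im kd_{1}(\tau)}\sum_{j<\ell}\frac{1}{j!}\Big[\big((\tilde\bh-\tilde d(\tau))\cdot\widetilde D\big)^{j}\eta\Big](x(\tau))
\end{align*}
is continuous, also where the path meets $\Sigma$. Its derivative telescopes to terms that contain $\ell$ derivatives of $\eta$. By \eqref{slow}, comparison of its values at the two ends gives
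\begin{align}
\label{taylor}
e^{-\im kh_{1}}\eta(x_{0})=\sum_{j<\ell}\frac{1}{j!}Y^{j}\eta(x_{0})+O(k^{3-\gamma\ell}).
\end{align}

Write $kh_{1}=\beta+2\pi n$ with $n\in\Z$ and $|\beta|\leq\pi$. Then \eqref{taylor} says that $\mathcal{E}(Y)\eta(x_{0})=O(k^{3-\gamma\ell})$, where $\mathcal{E}(z)$ is the Taylor polynomial of degree $\ell-1$ of $e^{z+\im\beta}-1$. The same holds with $Y^{j}\eta$ in place of $\eta$.

The function $(z+\im\beta)/(e^{z+\im\beta}-1)$ is holomorphic in $|z|<\pi$. Its Taylor polynomial $\mathcal{B}(z)$ of degree $\ell-1$ has coefficients bounded uniformly in $\beta$, and $\mathcal{B}(z)\mathcal{E}(z)-(z+\im\beta)$ contains only powers of degree at least $\ell$. Using \eqref{slow} once more, we obtain
\begin{align}
\label{relation}
Q_{\bh}\widetilde D^{\alpha}y(x_{0})=O(k^{3-\gamma\ell}),\qquad Q_{\bh}=Y+\im\beta=\bh\cdot\nabla-2\pi\im n.
\end{align}

\emph{Step 3: contradiction.} Let $Q=\prod_{\bh\in\mathcal{P}}Q_{\bh}$. At each point of $X$, \eqref{relation} holds for one of the factors. The product of the other factors is a polynomial in $\widetilde D$ of degree less than $J$, with bounded coefficients. Therefore $\Vert Qy\Vert\leq C_{\ell}k^{3-\gamma\ell}$.

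On the other hand, $Q_{\bh}=\im k|\bh|(e\cdot D-a)$ with $e=\bh/|\bh|$ and $a=2\pi n/(k|\bh|)$. Since $|\bh|\geq r_{0}/2$, we have $|a|\leq2$ for large $k$. At most $J$ applications of \eqref{lower} give
\begin{align*}
\tfrac12\leq\Vert y\Vert\leq(Ck)^{J}\Vert Qy\Vert+\negl\leq C_{\ell}k^{J+3-\gamma\ell}+\negl.
\end{align*}
This is false for large $k$ if we choose $\gamma\ell>J+3$.
\end{proof}

\subsection{The polynomial bound}

\begin{proof}[Proof of Theorem~\ref{thm_obs}(ii)]
Put $\tau=t^{-2}$. Pulled back to $X$, the Laplacian of $X_{t}$ is associated with the form
\begin{align*}
\mathfrak{q}_{\tau}(y)=\Vert\partial_{1}y\Vert^{2}+\tau\,\mathfrak{b}(y),\qquad\mathfrak{b}(y)=\Vert\partial_{2}y\Vert^{2}.
\end{align*}
Let $S_{n}(\tau)$ be the sum of its first $n$ eigenvalues. By Ky Fan's principle, $S_{n}(\tau)$ is the minimum of $\sum_{j\leq n}\mathfrak{q}_{\tau}(y_{j})$ over orthonormal families. Hence $S_{n}$ is concave, and $\mu_{n}=-S_{n}''$ is a positive measure. Locally uniformly in $\tau>0$ we have $0\leq S_{n}\leq Cn^{2}$, so $\mu_{n}$ has mass $O(n^{2})$ on compact intervals.

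Suppose that, for some $t$ and $\omega$, \eqref{obs} fails on $X_{t}$ for every power $\Lambda=k^{N}$, at arbitrarily large $k$. A critical pair remains critical when $L$ is decreased. So Lemma~\ref{lemma_critical} provides a critical sequence satisfying \eqref{seq}. Take $w$ from Lemma~\ref{lemma_smooth} on $X_{t}$, and normalize it so that $\Vert w\Vert=1$.

\emph{Step 1: two eigenvalues cross.} Let $b=\Vert D_{2}w\Vert^{2}\in[0,2]$ and $\sigma=\Vert(D_{2}^{2}-b)w\Vert$. Applying \eqref{lower} to the two factors $D_{2}\pm\sqrt b$, we find $\sigma\geq ck^{-4}$. The unit vector $w'=(D_{2}^{2}-b)w/\sigma$ is orthogonal to $w$, and $(D_{2}w,D_{2}w')=\sigma$. So the unit vectors $w_{\pm}=(w\pm w')/\sqrt2$ satisfy
\begin{align*}
\Vert D_{2}w_{+}\Vert^{2}-\Vert D_{2}w_{-}\Vert^{2}=2\sigma,\qquad\Vert(\Delta+k^{2})w_{\pm}\Vert=\negl.
\end{align*}

Fix $N$ and let $\eta=k^{-N-4}$. Let $E$ be the span of the eigenfunctions with eigenvalues in $[k^{2}-\eta,k^{2}+\eta]$. Projection onto $E$ changes $w_{\pm}$ negligibly in $H^{1}$. Pulling back to $X$ and normalizing, we obtain, for large $k$, unit vectors $y_{\pm}\in E$ with
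\begin{align*}
\mathfrak{b}(y_{+})-\mathfrak{b}(y_{-})\geq k^{-3}.
\end{align*}

Let $n-1$ be the number of eigenvalues below $k^{2}-\eta$. Then $n\leq Ck^{2}$, and $S_{n}(\tau)\geq S_{n-1}(\tau)+k^{2}-\eta$. In Ky Fan's principle, use the first $n-1$ eigenfunctions at $\tau$, together with $y_{-}$ at $\tau+s$ and with $y_{+}$ at $\tau-s$. This gives
\begin{align*}
S_{n}(\tau+s)+S_{n}(\tau-s)\leq2S_{n-1}(\tau)+2k^{2}+2\eta-sk^{-3}.
\end{align*}
With $s=8k^{3}\eta$ we conclude that
\begin{align*}
s\,\mu_{n}([\tau-s,\tau+s])\geq2S_{n}(\tau)-S_{n}(\tau+s)-S_{n}(\tau-s)\geq\tfrac12sk^{-3}.
\end{align*}

\emph{Step 2: crossings are rare.} Restrict $\tau$ to a compact interval $I\subset(0,\infty)$. For $K$ a power of two, let $M_{K}=\sum_{n\leq C_{I}K^{2}}\mu_{n}$, with $C_{I}$ large. This measure has mass $O(K^{6})$ on a neighborhood of $I$. Taking $K\in(k/2,k]$ in Step 1, we see that $\tau$ belongs to infinitely many of the sets
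\begin{align*}
G_{K}=\big\{\tau'\in I:\ M_{K}([\tau'-K^{-N},\tau'+K^{-N}])\geq K^{-3}/16\big\}.
\end{align*}
A maximal $3K^{-N}$-separated subset of $G_{K}$ has $O(K^{9})$ points. So $G_{K}$ is covered by $O(K^{9})$ intervals of length $6K^{-N}$, and $\limsup_{K}G_{K}$ has Hausdorff dimension at most $9/N$. These sets do not depend on $\omega$. Since $N$ and $I$ are arbitrary, the exceptional values of $\tau$, and hence of $t$, form a set of dimension zero.
\end{proof}

\begin{remark}
Rationality is used in two ways. It provides dense rays from every vertex, and it makes $D_{1}$ and $D_{2}$ globally defined. Theorem~\ref{thm_rect} also uses the fact that stretching preserves rectilinear polygons. We do not know whether its exceptional set is empty, or whether the exponent $2/3$ in Theorem~\ref{thm_rational} can be replaced by zero.
\end{remark}

\section{Convergence of the least squares method}

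\begin{proof}[Proof of Theorem~\ref{thm_fosls}]
Let $(\bpsi,v)\in\boldsymbol{V}\times W$, and put
\begin{align*}
\boldsymbol{r}_{1}=\im k\bpsi+\nabla v,\qquad r_{2}=\im kv+\nabla\cdot\bpsi,\qquad r_{3}=\bpsi\cdot\normal+v.
\end{align*}
Integration by parts gives
\begin{align*}
B_{k}(v,z)=(\boldsymbol{r}_{1},\nabla z)+\im k(r_{2},z)-\im k\langle r_{3},z\rangle_{\Gamma_{R}}\qquad\forall z\in W.
\end{align*}
Since $k\Vert z\Vert_{L^{2}(\Gamma_{R})}^{2}\leq C\Vert z\Vert_{k}^{2}$, \eqref{rho} yields
\begin{align*}
\Vert v\Vert_{k}+k\Vert\bpsi\Vert\leq C\rho(k)\big(\Vert\boldsymbol{r}_{1}\Vert^{2}+\Vert r_{2}\Vert^{2}+k\Vert r_{3}\Vert_{L^{2}(\Gamma_{R})}^{2}\big)^{1/2}.
\end{align*}
For $(\bpsi,v)=(\bphi-\bphi_{h},u-u_{h})$, the bracket is $R(\bphi_{h},u_{h})$. This proves \eqref{cea}.

For \eqref{conv}, Theorem~\ref{thm_rect} gives $\rho(k)\leq k^{N}$, and hence $\Vert u\Vert_{k}\leq k^{C}$. It remains to approximate $(\bphi,u)$. We need two regularity statements.

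First, by \cite{Groger}, the mixed problem for $1-\Delta$ on a polygon is well posed in $W^{1,q}$ for some $q\in(2,4)$. We apply this with the data $(1+k^{2})u\in L^{2}(\Omega)$ and $\im ku+g\in L^{2}(\Gamma_{R})$. With $\sigma=1-2/q$, it gives
\begin{align}
\label{groger}
\Vert u\Vert_{W^{1,q}}+\Vert u\Vert_{C^{0,\sigma}}\leq k^{C}.
\end{align}

Second, let $d(x)$ be the distance from $x$ to the vertices. Then $u$ extends to a solution of the Helmholtz equation on the disc of radius $cd(x)$ about $x$, with $L^{2}$ norm at most $k^{C}$. At Dirichlet and Neumann sides this follows by reflection. At a Robin side, reflect $(\partial_{\normal}-\im k)(u-e^{\im k\theta\cdot x})$ oddly, and integrate the resulting ordinary differential equation in the normal direction. As in Lemma~\ref{lemma_interior}, Cauchy's estimates give
\begin{align}
\label{analytic}
|\partial^{\alpha}u(x)|\leq k^{C}d(x)^{-1}\big(C\max(k,|\alpha|/d(x))\big)^{|\alpha|}.
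\end{align}

We approximate $u$ by its tensor product Gauss--Lobatto interpolant, and $\bphi$ by its Raviart--Thomas interpolant \cite{BBF}. Both respect the essential boundary conditions. On the reference square, the first is bounded on continuous functions, and the second on fields in $L^{q}$ with divergence in $L^{2}$. Their norms grow polynomially in $p$, as one sees by expanding in Legendre polynomials. Put $\delta=e^{-p}$. All cell sides have length at least $c_{*}\delta/4$.

Consider a cell at distance $d\geq\delta$ from the vertices. By \eqref{mesh}, its diameter is at most $4c_{*}\min(p/k,d)$. By \eqref{analytic}, the Taylor polynomial of degree $p$ of $u$ approximates $u$ and its first two derivatives on the cell with error at most $k^{C}\delta^{-C}(Cc_{*})^{p-1}$. The interpolants reproduce this polynomial and its gradient. Scaling to the cell costs a further factor $(p/\delta)^{C}$. So, for $c_{*}$ small enough, all these cells together contribute at most $k^{C}e^{-p}$ to $R^{1/2}$.

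The remaining cells are boundedly many, and their sides are comparable to $\delta$. By \eqref{groger} and scaling, the $H^{1}$ error of $u$ and the $L^{2}$ error of $\bphi$ on them are at most $k^{C}\delta^{\sigma}$. The divergence and the normal trace of the interpolant of $\bphi$ are the $L^{2}$ projections of $\nabla\cdot\bphi=-\im ku$ and of $\bphi\cdot\normal$. On $\Gamma_{R}$ the latter equals $\im k^{-1}g-u$. These functions are bounded by $k^{C}$, so the corresponding errors, and the boundary error of $u$, are at most $k^{C}\delta^{1/2}$.

Altogether $\min R^{1/2}\leq k^{C}e^{-\sigma p}$, and \eqref{conv} follows from \eqref{cea}.
\end{proof}

\end{document}
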